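\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\stardot}{\mathop{*\cdot}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spec}{spec}
\renewcommand{\Re}{\operatorname{Re}}
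\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title[Existence and sharp non-uniqueness for SQG]{Weak Solutions to the 2D Quasi-geostrophic Equations: Unbounded Data and Sharp Non-uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study weak solutions to the inviscid surface quasi-geostrophic equations in the plane. We prove global existence for every bounded temperature, with no size condition on the velocity, and more generally for temperatures with critical local singularities and almost linear growth. We also prove that bounded weak solutions are not unique, without forcing, even for a compactly supported datum lying in $C^\alpha$ for every $\alpha<1$. The threshold between uniqueness and non-uniqueness is an Osgood condition on the $L^p$ norms of the temperature gradient.
\end{abstract}

\maketitle
\tableofcontents

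\section{Introduction}

\noindent In \cite{AACK}, Ambrose, Aschoff, Cozzi, and Kelliher constructed global weak solutions to the inviscid SQG equations,
\begin{equation}\label{SQG}\tag{$SQG_0$}
\begin{cases}
\partial_t\theta+u\cdot\nabla\theta=0 &\text{in }[0,\infty)\times\R^2,\\
u=K*\theta\ \text{ up to a function of time} &\text{in }[0,\infty)\times\R^2,\\
(\theta,u)|_{t=0}=(\theta_0,u_0)&\text{in }\R^2,
\end{cases}
\end{equation}
for data in $L^\infty\times L^2_{ul}$. Here $K$ is the kernel of $\cR=\nabla^\perp\Lambda^{-1}$, and $\Lambda=(-\Delta)^{1/2}$. Their solutions obey the \emph{Serfati identity}
\begin{equation}\label{Serfati}
u(t)-u_0=-\int_0^t(S_N\nabla K)\stardot(\theta u)\,ds+(H_NK)*(\theta(t)-\theta_0),\qquad N\in\mathbb Z,
\end{equation}
where $S_N$ and $H_N$ are the low and high frequency cutoffs at $2^N$. Their main theorem also asserts non-uniqueness. The other solutions come from an accelerating change of frame, which adds a function of time to the right side of \eqref{Serfati}. They left open whether uniqueness can fail for rapidly decaying data.

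We strengthen both parts of their theorem and answer this question. For non-decaying $\theta$, set
\begin{equation}\label{R0}
\cR_0\theta(x)=\mathrm{p.v.}\int\big(K(x-y)-S_0K(-y)\big)\theta(y)\,dy .
\end{equation}
We say that $(\theta,u)$ satisfies the \textbf{constitutive law} if $u-\cR_0\theta$ is constant in $x$. On $L^\infty\times L^2_{ul}$ this is equivalent to the law used in \cite{AACK}, because a polynomial of sublinear growth is constant. A \textbf{growth bound} is a nondecreasing function $\omega\colon[1,\infty)\to(0,\infty)$ such that $\omega(r)/r$ is nonincreasing and
\begin{equation}\label{Dini}
\int_1^\infty\frac{\omega(r)}{r^2}\,dr<\infty .
\end{equation}
Let $\jp x=(1+|x|^2)^{1/2}$, let $L^\infty_\omega$ be the space of functions bounded by a multiple of $\omega(\jp x)$, and let $Y$ be the Lorentz space $L^{4/3,2}(\R^2)$, which contains $L^{4/3}$.

\begin{theorem}\label{T:exist}
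Let $\omega$ be a growth bound, let $\theta_0\in Y+L^\infty_\omega$, and let $(\theta_0,u_0)$ satisfy the constitutive law. Then \eqref{SQG} has a global weak solution. If $\theta_0\in L^\infty$, the solution can be chosen to satisfy $\|\theta(t)\|_\infty\le\|\theta_0\|_\infty$ and \eqref{Serfati}. If in addition $u_0\in L^2_{ul}$, then
\begin{equation}\label{log}
\|u(t)\|_{L^2_{ul}}\le C\|u_0\|_{L^2_{ul}}+C\|\theta_0\|_\infty\log\big(2+t\|\theta_0\|_\infty\big).
\end{equation}
\end{theorem}

We call a weak solution \textbf{admissible} if $\theta\in L^\infty_t(L^2\cap L^\infty)$, $u=\cR\theta$, and $\|\theta(t)\|_2\le\|\theta_0\|_2$ for all $t$. Admissible solutions satisfy \eqref{Serfati}, so no change of frame is involved in the next result.

\begin{theorem}\label{T:nonunique}
Let $\Gamma\colon[2,\infty)\to[1,\infty)$ be nondecreasing.
\begin{enumerate}
\item[(i)] Suppose that $\int_2^\infty dp/\Gamma(p)<\infty$. Then there is a compactly supported radial function $\theta_0$, smooth away from the origin, with
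\[
\|\nabla\theta_0\|_p\le\Gamma(p)\quad\text{for all }p\in[2,\infty),
\]
which is the datum of uncountably many admissible solutions. No two of them agree on any interval $[0,T]$, $T>0$. Each is a vanishing viscosity limit of smooth solutions whose data converge to $\theta_0$ in every $W^{1,p}$, $2\le p<\infty$.
\item[(ii)] Suppose that $\int_2^\infty dp/\Gamma(p)=\infty$. If an admissible solution satisfies $\|\nabla\theta(t)\|_p\le\Gamma(p)$ for all $p\in[2,\infty)$ and $t\in[0,T]$, then every admissible solution with the same datum agrees with it on $[0,T]$.
\end{enumerate}
\end{theorem}

Radial data are stationary solutions, so for them the two parts are exactly complementary. Taking $\Gamma(p)=1+p\log^2p$ gives non-uniqueness for a datum in $C^\alpha_c(\R^2)$ for every $\alpha<1$, whereas a compactly supported Lipschitz radial datum has only one admissible solution.

\begin{remark}
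Condition \eqref{Dini} is exactly what makes \eqref{R0} converge absolutely at infinity for all $\theta\in L^\infty_\omega$. It allows $\omega(r)=r^a$ for every $a<1$. Theorem~\ref{T:exist} also covers $\theta_0\in L^p_{ul}$ for $p>10/3$, and $\theta_0\in BMO$: the part of $\theta_0$ where $|\theta_0|>\jp x^a$ lies in $L^{4/3}$ when $a$ is close to $1$. The bound \eqref{log} replaces the exponential bound of \cite{AACK}.

We do not know whether existence holds for all data in $L^p_{ul}$ when $4/3\le p\le10/3$, or whether the logarithm in \eqref{log} is needed. Nor do we show that the solutions of Theorem~\ref{T:nonunique}(i) remain continuous.
\end{remark}

We use the symmetrized weak formulation of \cite{Resnick,Marchand}. For $\phi\in C_c^\infty(\R^2)$, choose an open ball $\mathsf B\supset\supp\phi$, put $\theta_{\mathsf B}=1_{\mathsf B}\theta$, and let
\begin{equation}\label{Q}
\begin{split}
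Q_\phi(\theta,u)={}&\frac12\iint K(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))\,\theta_{\mathsf B}(x)\theta_{\mathsf B}(y)\,dx\,dy\\
&+\int\theta\,(u-\cR\theta_{\mathsf B})\cdot\nabla\phi\,dx .
\end{split}
\end{equation}
This does not depend on $\mathsf B$, and it equals $\int\theta u\cdot\nabla\phi$ when $\theta\in L^2_{loc}$.

\begin{definition}
A weak solution to \eqref{SQG} is a pair $(\theta,u)$ with $\theta\in L^\infty_{loc}([0,\infty);Y+L^\infty_\omega)$ for some growth bound $\omega$, such that $u(t)=\cR_0\theta(t)+m(t)$ with $m$ continuous, $u(0)=u_0$, and
\[
\int\phi\,\theta(t)\,dx-\int\phi\,\theta_0\,dx=\int_0^tQ_\phi(\theta(s),u(s))\,ds
\]
for all $\phi\in C_c^\infty(\R^2)$ and $t\ge0$.
\end{definition}

\smallskip\noindent\textbf{Our approach.} There are three phases.

\smallskip\noindent\textbf{Phase I.} We build a smooth radial vortex with one dominant unstable mode, of angular frequency $3$. The instability is a resonance between neutral waves on the rising and the falling part of the profile. The angular velocity vanishes at the center of the vortex, so a small copy placed there keeps its own frequency.

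\smallskip\noindent\textbf{Phase II.} We nest infinitely many copies of this vortex, which we call rings, each slightly faster than the one outside it. A disturbance grows on one ring and seeds the next through its third moment. It reaches any given ring in a time bounded independently of the depth at which it started.

This architecture, including the three-fold symmetry, the slowly increasing rates, and the final compactness argument, is the one used by Coiculescu \cite{C1,C2} for the 2D Euler equations. For SQG there are two further obstacles: the nonlinearity loses a derivative, and a ring that has left the linear regime is not known to stay smooth. We therefore propagate only Lebesgue norms and one weighted $L^2$ norm. The linearized flow acts only on test functions, as in Lin's duality method \cite{Lin}. Consecutive rings are nearly resonant, so the seed produced during the linear regime is larger than anything the uncontrolled remainder can produce afterwards. No computer assistance is used.

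\smallskip\noindent\textbf{Phase III.} For bounded data we use the Serfati identity of \cite{AACK}, but only to control local averages of $u$, whose oscillation is bounded in $BMO$. For unbounded data we compare $|\theta|$ with a growing barrier. The velocity is exponentially integrable on each dyadic shell, and this keeps the excess over the barrier in $Y$.

\smallskip\noindent\textbf{A brief history.} The mathematical study of SQG began with Constantin, Majda, and Tabak \cite{CMT}. Global weak solutions are due to Resnick \cite{Resnick} in $L^2$, Marchand \cite{Marchand} in $L^p$ for $4/3<p<\infty$, De Rosa, Latocca, and Park \cite{DLP} in $L^{4/3}(\mathbb T^2)$, and Constantin, Ignatova, and Nguyen \cite{CIN} in $Y$. Our compactness lemma uses the non-concentration idea of \cite{DLP,CIN}.

Convex integration gives non-uniqueness on the torus at negative regularity \cite{BSV}, in $C_tL^p$ for $p$ slightly above $4/3$ \cite{BJN}, and, by work of Dai \cite{Dai}, in $C_tL^p$ for all $p<3$. With a force, Castro, Faraco, Mengual, and Solera \cite{CFMS} proved sharp non-uniqueness by constructing unstable SQG vortices and following Vishik \cite{Vishik}. To our knowledge, non-uniqueness of bounded solutions without a force, other than by a change of frame, was open.

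For the unforced Euler equations with unbounded vorticity, cascades of instabilities were recently found by Coiculescu \cite{C1,C2}, Choi \cite{Choi}, and Hou, Qin, Song, and Zhang \cite{HQSZ1,HQSZ2}. An Osgood dichotomy for a class of Euler data is proved in \cite{HQSZ2}. Part (ii) of Theorem~\ref{T:nonunique} is Yudovich's argument \cite{Yudovich}, included to show that part (i) is optimal.

\smallskip\noindent\textbf{Organization of the paper.} Section~\ref{S:prelim} collects standard facts and a compactness lemma. Phases I and II occupy Sections~\ref{S:vortex} and~\ref{S:nonunique}. Phase III is carried out in Sections~\ref{S:apriori} and~\ref{S:exist}, which are independent of the two before them.

\section{Notation and preliminary lemmas}\label{S:prelim}

\subsection{Kernels and function spaces}
We have $\nabla^\perp=(-\partial_2,\partial_1)$ and $\Lambda^{-1}f=(2\pi|x|)^{-1}*f$. Fix a radial Schwartz function $\chi$ whose Fourier transform has compact support and equals $1$ near $0$. Put $S_Nf=2^{2N}\chi(2^N\cdot)*f$ and $H_N=\mathrm{Id}-S_N$. For a vector field $F$, $(\nabla K\stardot F)^i=\sum_j\partial_jK^i*F^j$. We will use
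\[
|\nabla^kS_0K(x)|\le C_k\jp x^{-2-k},\qquad |K(x)-S_0K(x)|\le C|x|^{-3}\quad(|x|\ge1),
\]
and $\|\cR f\|_q\le Cq\|f\|_q$ for $2\le q<\infty$.

If $\theta\in L^\infty$ and $u=\cR_0\theta+m$, then $m=S_0u(0)$ and $\|u\|_{BMO}\le C\|\theta\|_\infty$. The standard properties of $BMO$ then give
\begin{gather}
\int2^{2N}\jp{2^N(x-y)}^{-3}\,|u(y)-S_Nu(x)|\,dy\le C\|\theta\|_\infty,\label{BMO1}\\
\|u-S_Nu(x)\|_{L^2(B_1(x))}\le C(1+|N|)\|\theta\|_\infty .\label{BMO2}
\end{gather}

We norm $Y$ using the maximal rearrangement $f^{**}$, as in \cite{BS}. It is a reflexive Banach lattice, it embeds in $L^{5/4}_{loc}$, and it contains $L^1\cap L^2$ as a dense subspace. The operator $\cR$ is bounded on $Y$, and a linear contraction of both $L^1$ and $L^\infty$ is a contraction of $Y$. O'Neil's inequality \cite{ONeil} gives
\begin{equation}\label{HLS}
\iint\frac{|f(x)||g(y)|}{|x-y|}\,dx\,dy\le C\|f\|_Y\|g\|_Y .
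\end{equation}
For $M\ge1$, define the lattice norm
\[
\|f\|_{Y_M}=\inf\{M^{-1}\|f_1\|_2+\|f_2\|_Y: f=f_1+f_2\}.
\]
Then $\cR$ is bounded on $Y_M$ uniformly in $M$, and $\|f\|_{Y_M}\to0$ as $M\to\infty$ for each $f\in Y$.

\subsection{Viscous solutions and their limits}
For $\nu>0$ and a datum in $C_c^\infty$, the equation
\begin{equation}\label{visc}
\partial_t\theta+u\cdot\nabla\theta=\nu\Delta\theta
\end{equation}
with $u=\cR\theta$ has a unique global smooth solution, which is bounded in every $H^k$ on bounded time intervals \cite{Resnick,CW}. With $u$ frozen, the linear equation \eqref{visc} obeys the comparison principle, contracts every $L^p$, and preserves rapid decay.

\begin{lemma}\label{L:compact}
Let $(\theta_n,u_n)$ be smooth solutions of \eqref{visc} with $\nu_n\to0$ and $u_n=\cR_0\theta_n+m_n(t)$, and let $\theta_n(0)\to\theta_0$ as distributions. Suppose that on each interval $[0,T]$ the $m_n$ are uniformly bounded and equicontinuous, and that $|\theta_n|\le C_T\,\omega(\jp x)+P_n$, where
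\[
\sup_{n,t}\|P_n(t)\|_Y<\infty,\qquad\lim_{M\to\infty}\sup_{n,t}\|P_n(t)\|_{Y_M}=0 .
\]
Then, along a subsequence, $m_n\to m$ and $\int\phi\theta_n\to\int\phi\theta$ locally uniformly in time for each $\phi\in C_c^\infty$. With $u=\cR_0\theta+m$, we have $Q_\phi(\theta_n,u_n)\to Q_\phi(\theta,u)$ boundedly and pointwise on each $[0,T]$, and $(\theta,u)$ is a weak solution.
\end{lemma}

\begin{proof}
The kernel in the first term of \eqref{Q} is $O(|x-y|^{-1})$, so that term is bounded by \eqref{HLS}. For $x\in\supp\phi$,
\begin{equation}\label{far}
(u_n-\cR\theta_{n,\mathsf B})(x)=m_n+\int\big(1_{\mathsf B^c}(y)K(x-y)-S_0K(-y)\big)\theta_n(y)\,dy .
\end{equation}
This kernel and its $x$-gradient are $O(\jp y^{-3})$. By \eqref{Dini}, $\int\jp y^{-3}|\theta_n|$ is bounded and has uniformly small tails. Hence $Q_\phi(\theta_n,u_n)$ is bounded, and the functions $t\mapsto\int\phi\theta_n$ are equi-Lipschitz. The Arzel\`a--Ascoli theorem gives the subsequence. For each $t$ we have $\theta_n(t)\rightharpoonup\theta(t)$ in $L^{5/4}_{loc}$, and $\theta$ inherits the bound in $Y+L^\infty_\omega$.

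Fix $t$. The functions \eqref{far} converge uniformly on $\supp\phi$, so the second term of \eqref{Q} converges. So does the part of the first term where $|x-y|>\delta$, since there the kernel is bounded. Given $\eps>0$, write $|\theta_{n,\mathsf B}|=f_1+f_2$ with $f_1,f_2\ge0$, $\|f_1\|_2\le C_\eps$, and $\|f_2\|_Y\le\eps$. By Young's inequality and \eqref{HLS}, the part where $|x-y|\le\delta$ is at most $C\delta C_\eps^2+C\eps$, uniformly in $n$. Thus $Q_\phi$ converges, and we may pass to the limit in the equation.
\end{proof}

\section{An unstable vortex}\label{S:vortex}

\noindent We identify $\R^2$ with $\mathbb C$ and write $y=re^{i\vartheta}$. Let $\Theta\in C_c^\infty$ be radial and constant near $0$. Then $\cR\Theta=\Omega(r)y^\perp$, where $\Omega$ is smooth on $\R^2$ with bounded derivatives. With $h=\Theta'/r$, the equation linearized at $\Theta$ is
\[
\partial_tw+\Omega\,\partial_\vartheta w-h\,\partial_\vartheta\Lambda^{-1}w=0 .
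\]
Let $V_\ell$ be the space of functions $F(r)e^{-i\ell\vartheta}$ in $H^3(\R^2)$. For $\varphi\in V_\ell$, the linearized equation gives
\begin{equation}\label{adj}
\frac d{dt}\int w\varphi=-i\ell\int w\,\cB\varphi,\qquad\cB\varphi:=\Omega\varphi-\Lambda^{-1}(h\varphi).
\end{equation}
When $\ell=0$, we read $\ell\cB$ as $0$. When $\ell\ge1$, $h\varphi$ has compact support and mean zero, so $\cB$ is a compact perturbation of multiplication by $\Omega$ on $V_\ell$. Its non-real spectrum therefore consists of isolated eigenvalues of finite multiplicity.

\begin{prop}\label{P:vortex}
There is such a $\Theta$ with the following properties.
\begin{enumerate}
\item[(a)] $\Omega(0)=0$.
\item[(b)] On $V_3$, the spectrum of $\cB$ in $\{\Im z>0\}$ is a single algebraically simple eigenvalue $c$. For $\ell=6,9,\dots$, the spectrum on $V_\ell$ lies in $\{\ell\Im z\le\mu/4\}$, where $\mu=3\Im c$.
\item[(c)] The eigenfunction $\Phi=P(r)e^{-3i\vartheta}$ for $c$ satisfies $\int_0^\infty hPr^4\,dr\ne0$ and $\int_0^\infty hPr^{-3}\,dr\ne0$.
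\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: monotone profiles.} On angular mode $\pm\ell$, $\Lambda^{-1}$ acts by $\cG_\ell F(r)=\int_0^\infty g_\ell(r,s)F(s)s\,ds$, where
\[
g_\ell(r,s)=\frac1{2\pi}\int_0^{2\pi}\frac{\cos\ell\vartheta\,d\vartheta}{|r-se^{i\vartheta}|}
=\frac1r\sum_{k\ge0}\gamma_k\gamma_{k+\ell}\Big(\frac sr\Big)^{\ell+2k},\qquad\gamma_k=4^{-k}\binom{2k}k .
\]
The series is valid for $s<r$ and comes from
\begin{equation}\label{multipole}
\frac1{|y-z|}=\frac1{|y|}\sum_{k,l\ge0}\gamma_k\gamma_l\,(z/y)^k(\bar z/\bar y)^l,\qquad|z|<|y| .
\end{equation}
Thus $g_\ell$ is symmetric and positive, and it diverges logarithmically on the diagonal.

Let $0\le p\in C_c^\infty(0,\infty)$. Since $\nabla$ commutes with $\Lambda^{-1}$, the profile with radial derivative $-p$ has angular velocity $\Omega_p=-r^{-1}\cG_1p$. We have $\Omega_p=O(r^{-3})$ at infinity, and near $0$,
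\[
\Omega_p=-\alpha(p)+O(r^2),\qquad\alpha(p)=\frac12\int p\,\frac{dr}r .
\]
With $q=(p/r)^{1/2}$, define the bounded self-adjoint operator
\[
A(p)=\Omega_p+q\,\cG_3\,q\quad\text{on }L^2(\{p>0\},r\,dr),\qquad-\beta(p)=\max\spec A(p).
\]
The second term is compact and has a positive kernel. So if $-\beta(p)$ is an eigenvalue, it is simple and has a positive eigenfunction \cite[Theorem XIII.43]{RS}. Finally, $\Omega_{p(\cdot/\eps)}=\Omega_p(\cdot/\eps)$, and the unitary dilation $f\mapsto\eps^{-1}f(\cdot/\eps)$ identifies $A(p)$ with $A(p(\cdot/\eps))$.

\smallskip
\emph{Step 2: a thin edge.} Take $p$ with $\{p>0\}=(1-\delta,1+\delta)$ and $\int p=1$. As $\delta\to0$, we have $\alpha(p)\to1/2$ and $\sup_{\{p>0\}}\Omega_p\to-\infty$.

The positive function $f_0=rq$ satisfies $A(p)f_0=-\mathfrak bf_0$, where $\mathfrak b=r^{-1}(\cG_1-\cG_3)p$. So $A(p)+\mathfrak b=q\cG_3q-(q\cG_3qf_0)/f_0$, which is nonpositive by the Schur test. Hence $\min\mathfrak b\le\beta(p)\le\max\mathfrak b$, the extrema being over $\supp p$. The function $g_1-g_3$ is continuous at $(1,1)$, so
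\[
\beta(p)\to(g_1-g_3)(1,1)=\frac1{2\pi}\int_0^{2\pi}\Big(\sin\frac{3\vartheta}2+\sin\frac{5\vartheta}2\Big)d\vartheta=\frac{16}{15\pi}.
\]
Note that $15\pi/32-1\approx0.47$. We may therefore fix $p$ so that, with $\alpha=\alpha(p)$, $\beta=\beta(p)$, and $A=A(p)$, the number $-\beta$ is an isolated eigenvalue of $A$ and
\[
0<\tfrac14\beta<\alpha-\beta<\tfrac34\beta .
\]

\smallskip
\emph{Step 3: a tunable profile.} For $b\in[\frac14,\frac34]$ and small $\rho>0$, let $p_b=bp+(1-b)p(\cdot/\rho)$. Then $\alpha(p_b)=\alpha$. After dilating the inner component, $A(p_b)$ acts on a fixed space and is norm continuous in $b$. As $\rho\to0$, it converges in norm, uniformly in $b$, to
\[
bA\oplus\big(-b\alpha+(1-b)A\big).
\]
The second block is at most $-b\alpha<-b\beta$, so the top of the spectrum of the limit is the simple isolated eigenvalue $-b\beta$. Fix $\rho$ so small that $-\beta(p_b)$ is a simple isolated eigenvalue for every $b$, and
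\begin{equation}\label{IVT}
\beta(p_{1/4})<\alpha-\beta<\beta(p_{3/4}).
\end{equation}

\smallskip
\emph{Step 4: resonance.} For small $\eps>0$, let $\Theta$ have compact support and satisfy
\[
\Theta'=-p+p_b(\cdot/\eps).
\]
Then $\Omega=\Omega_p-\Omega_{p_b}(\cdot/\eps)$, which gives (a). The map $Fe^{-i\ell\vartheta}\mapsto|h|^{1/2}F$ intertwines $\cB$ with
\[
\cM_\ell=\Omega-|h|^{1/2}\cG_\ell|h|^{1/2}\sgn h=\begin{pmatrix}D^-_\ell&-\cC_\ell\\ \cC_\ell^*&D^+_\ell\end{pmatrix},
\]
acting on $L^2(\{h<0\},r\,dr)\oplus L^2(\{h>0\},r\,dr)$. The operators $D^\pm_\ell$ are self-adjoint.

On the kernel of the intertwining map, $\cB$ is multiplication by $\Omega$. The map is therefore injective on the generalized eigenspace of any non-real eigenvalue. Conversely, let $\cM_\ell f=zf$ with $z\notin\R$. Then $F=(\Omega-z)^{-1}\cG_\ell(|h|^{1/2}f\sgn h)$ satisfies $|h|^{1/2}F=f$, and $\varphi=Fe^{-i\ell\vartheta}$ solves $\varphi=(\Omega-z)^{-1}\Lambda^{-1}(h\varphi)$. Iterating this equation shows that $\varphi\in V_\ell$. So it suffices to study $\cM_\ell$.

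Dilate the second component by $\eps$, and let $q_b=(p_b/r)^{1/2}$. Then
\[
D^-_3=A+O(\eps^3),\qquad D^+_3=-\alpha-A(p_b)+O(\eps^2),
\]
and $\cC_\ell$ has kernel $\eps^{1/2}q(r)g_\ell(r,\eps s)q_b(s)$. In particular, $\|\cC_\ell\|\le C\eps^{1/2}(C\eps)^\ell$. By \eqref{IVT} and continuity in $b$, we can choose $b=b(\eps)$ so that
\[
\max\spec D^-_3=\min\spec D^+_3=:c_0 .
\]
Let $\eps\to0$ along a sequence on which $b(\eps)$ converges. Then $c_0$ is a simple eigenvalue of each $D_3^\pm$, at a distance from the rest of the spectrum that is bounded below. The unit eigenfunctions $e^\pm$ converge to positive functions. The kernel of $\eps^{-7/2}\cC_3$ converges to $\gamma_3r^{-4}s^3q(r)q_b(s)$, so $k_0:=\langle\cC_3e^+,e^-\rangle$ is comparable to $\eps^{7/2}$.

By first-order perturbation theory \cite{Kato}, the part of $\cM_3$ with spectrum near $c_0$ is two-dimensional. In a basis within $O(\eps^{7/2})$ of $(e^-,0)$, $(0,e^+)$, its matrix is
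\[
\begin{pmatrix}c_0&-k_0\\ k_0&c_0\end{pmatrix}+O(\eps^7).
\]
So there are two simple eigenvalues $c_0\pm ik_0+O(\eps^7)$. The upper one, $c$, has an eigenvector $(f_1,f_2)=(e^-,-ie^+)+o(1)$.

Now let $z$ be any non-real eigenvalue of $\cM_\ell$. Pair each row of the eigenvalue equation with the corresponding component of the eigenvector and take imaginary parts. This shows that the two components have equal norms. Hence $z$ is within $\|\cC_\ell\|$ of both $\spec D^-_\ell$ and $\spec D^+_\ell$. For $\ell=3$ this forces $|z-c_0|\le\|\cC_3\|$, so $z$ is one of the two eigenvalues just found. For $\ell\ge6$ it gives $\ell|\Im z|\le C\eps^{13/2}$, whereas $\mu$ is comparable to $\eps^{7/2}$. This proves (b) for small $\eps$.

Finally, for any $m$,
\[
\int hPr^m\,r\,dr=-\int qf_1r^m\,r\,dr+\eps^{m+1/2}\int q_bf_2r^m\,r\,dr .
\]
Both integrals on the right have nonzero limits, by positivity. The first term dominates when $m=3$ and the second when $m=-4$. This proves (c).
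\end{proof}

We fix $\Theta$ from now on and set $\zeta=-3ic$, so that $\Re\zeta=\mu>0$. Let $\Pi$ be the spectral projection onto $\Phi$ on $V_3$, and let $\Pi=0$ on the other $V_\ell$. Since $\cB$ is bounded, (b) implies that for $\ell\in\{0,3,6,\dots\}$ and $\varphi\in V_\ell$,
\begin{equation}\label{semigroup}
\|e^{-i\ell\sigma\cB}(\varphi-\Pi\varphi)\|_{H^3}\le C_\varphi e^{\mu\sigma/2},\qquad\sigma\ge0 .
\end{equation}
The operator $\cB$ is symmetric for the bilinear form $(\varphi_1,\varphi_2)=\int hF_1F_2\,r\,dr$. As $c$ is algebraically simple, it follows that $(\Phi,\Phi)\ne0$ and $\Pi\varphi=(\varphi,\Phi)\Phi/(\Phi,\Phi)$. By (c), the constants
\[
\kappa=\frac1{(\Phi,\Phi)}\int hPr^4\,dr,\qquad\kappa'=3i\gamma_3\int hPr^{-3}\,dr
\]
are nonzero. If $\varphi\in V_3$ equals $\bar y^3$ on $\supp h$, then $\Pi\varphi=\kappa\Phi$.

\section{Non-uniqueness without forcing}\label{S:nonunique}

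\subsection{The nested rings}
Given $L\in(1,2)$ and a small $\lambda_*>0$, consider any sequence with
\begin{equation}\label{lambda}
0<\lambda_k\le\lambda_*,\qquad\lambda_{k+1}\ge\lambda_k^2\qquad(k\ge0),
\end{equation}
and define
\[
d_0=1,\qquad d_{k+1}=\lambda_kd_k,\qquad s_k=\lambda_k^6,\qquad\bar\theta_k(x)=L^kd_k\,\Theta(x/d_k).
\]
We call a function \emph{symmetric} if it is invariant under rotation by $2\pi/3$. Fix a real symmetric $\varphi_0\in C_c^\infty$ with $\int\varphi_0\Phi=1$. Given $B\ge1$, let $\theta^n$ solve \eqref{visc} with $u=\cR\theta^n$ and
\[
\nu=d_{n+1}^{10},\qquad\theta^n(0,x)=\sum_{j=0}^n\bar\theta_j(x)+Bs_nL^nd_n\,\varphi_0(x/d_n).
\]

\begin{prop}\label{P:cascade}
There are $L\in(1,2)$, $B\ge1$, and $\lambda_*,\eps_0>0$ with the following property. For every sequence satisfying \eqref{lambda} and all $0\le k\le n$, there is a time
\[
0<T_k\le\frac6\mu\sum_{j=k}^nL^{-j}\log\frac1{\lambda_j}\quad\text{at which}\quad\Big|\int\theta^n(T_k,d_ky)\Phi(y)\,dy\Big|\ge\frac{\eps_0}2L^kd_k .
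\]
\end{prop}

Fix $n$. Write $\theta^n=\sum_{j\le n}\theta_j$, where each $\theta_j$ solves the linear equation \eqref{visc} with the full velocity $\cR\theta^n$. Its datum is $\bar\theta_j$, with the seed added when $j=n$. Let $w_j=\theta_j-\bar\theta_j$. All these functions are symmetric.

We argue in stages $k=n,n-1,\dots,0$. Stage $k$ takes place on $[T_{k+1},T_k]$, where $T_{n+1}=0$. \emph{During stage $k$ we merge the inner rings: $\theta_{k+1}$ and $w_{k+1}$ denote the sums over all indices $j\ge k+1$.} These sums are zero when $k=n$.

In the \emph{units of ring $j$}, length, time, and amplitude are measured in multiples of $d_j$, $L^{-j}$, and $L^jd_j$. In these units $\bar\theta_j$ becomes $\Theta$, and the viscosity becomes $\nu_j\le d_{n+1}^8$. Let $W_j$ be $w_j$ in its own units. In the units of ring $j$, the function $w_i$ becomes
\[
W_{ij}(y)=L^{i-j}\varrho\,W_i(y/\varrho),\qquad\varrho=d_i/d_j .
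\]
In this section, $C$ denotes constants depending only on $\Theta$ and $\varphi_0$. We assume that $\lambda_*\le1/4$ and $B\lambda_*^6\le1$. Since the linear equation contracts $L^2$ and $L^\infty$,
\begin{equation}\label{apriori}
\|W_j\|_2+\|W_j\|_\infty\le C\qquad(0\le j\le k+1).
\end{equation}
We will follow the quantities
\[
X_j=\|\jp y^{9/2}W_j\|_2,\qquad a_j=\int W_j\Phi\,dy,\qquad M_j=\int W_j\,\bar y^3\,dy,
\]
which satisfy $|a_j|+|M_j|\le CX_j$. Let $D=2^9$ and $\bar\lambda_j=\max(\lambda_{j-1},\lambda_j)$, with $\bar\lambda_0=\lambda_0$. We measure the forcing from inside, the forcing from outside, and the total error by
\begin{gather*}
F_j=\sum_{i=j+1}^{k+1}D^{i-j}\Big(\frac{d_i}{d_j}\Big)^6X_i,\qquad
G_j=\nu_j+\sum_{i=0}^{j-1}D^{j-i}\Big(\frac{d_i}{d_j}\Big)^{11/2}X_i,\\
E_j=G_j+X_j^2+\bar\lambda_jX_j .
\end{gather*}

\subsection{Estimates for one ring}
In the next lemma, $\sigma$ is the time since $T_{k+1}$ in the units of the ring under consideration, a dot denotes $d/d\sigma$, and
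\[
I_j(\sigma)=e^{\mu\sigma/2}X_j(0)+\int_0^\sigma e^{\mu(\sigma-\sigma')/2}(F_j+E_j)\,d\sigma' .
\]

\begin{lemma}\label{L:ring}
For $0\le j\le k$ and any $\delta>0$,
\begin{align}
|\dot a_j-\zeta a_j|&\le C(F_j+E_j),\label{r1}\\
|\dot a_j-\zeta a_j-\kappa'Ls_jM_{j+1}|&\le C\big(\lambda_j^{1/2}s_jX_{j+1}+s_jF_{j+1}+E_j\big),\label{r2}\\
|M_j-\kappa a_j|&\le\delta X_j+C_\delta I_j,\label{r3}\\
X_j(\sigma)&\le CI_j(\sigma)+C\int_0^\sigma e^{\mu(\sigma-\sigma')/2}|a_j|\,d\sigma' .\label{r4}
\end{align}
For the merged rings, if $\lambda_*$ is small,
\begin{equation}\label{r5}
X_{k+1}(\sigma)\le Ce^{\mu\sigma/4}\big(1+X_{k+1}(0)\big)+C\int_0^\sigma e^{\mu(\sigma-\sigma')/4}G_{k+1}\,d\sigma' .
\end{equation}
\end{lemma}

\begin{proof}
We work in the units of ring $j$ and drop the index $j$ from $W,X,a,F,G,E,I$. Let $U$ be the velocity induced by all the $\bar\theta_i$ with $i\ne j$, and let $v=\sum_{i\ne j}\cR W_{ij}$. Since $U$ and $\cR\Theta$ are azimuthal,
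\begin{equation}\label{Weq}
\dot W+(\cR\Theta+U+\cR W+v)\cdot\nabla W+(\cR W+v)\cdot\nabla\Theta=\nu_j\Delta(W+\Theta).
\end{equation}

\emph{Step 1: the other rings.} By Proposition~\ref{P:vortex}(a), $|\cR\Theta(y)|\le C|y|^3$. So the outer rings contribute at most $C\lambda_{j-1}^2|y|^3$ to $|U|$. The inner rings contribute at most $C\lambda_j^2$ to $\|U\|_2$ and, by \eqref{apriori}, to $\|v\|_2$. For $i<j$ we have $\|W_{ij}\|_2\le(d_i/d_j)^2X_i$, so the outer rings contribute at most $G$ to $\|v\|_2$. Thus
\begin{equation}\label{Uv}
\|\jp y^{-9/2}U\|_2\le C\bar\lambda_j,\qquad\|v\|_2\le C\bar\lambda_j+G .
\end{equation}

For $i>j$, let $\varrho=d_i/d_j$ and $f(z)=\varrho W_i(z/\varrho)$. Then $\||z|^{9/2}f\|_2\le\varrho^{13/2}X_i$ and $\int\bar z^3f=\varrho^6M_i$. We claim that, with an error measured in $L^2$,
\begin{equation}\label{coupling}
\cR f\cdot\nabla\Theta=-h\,\partial_\vartheta\Lambda^{-1}f=-\frac{\gamma_3}\pi\varrho^6hr^{-4}\,\partial_\vartheta\Re\big(M_ie^{3i\vartheta}\big)+O\big(\varrho^{13/2}X_i\big).
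\end{equation}
Let $2r_0$ be the distance from $0$ to $\supp h$. On $|z|>r_0$, both $\|f\|_2$ and $\int|z|^3|f|$ are $O(\varrho^{13/2}X_i)$. On $|z|\le r_0$ we use \eqref{multipole}. The terms with $k-l\notin3\mathbb Z$ integrate to zero by symmetry, and those with $k=l$ are annihilated by $\partial_\vartheta$. The terms $(k,l)=(3,0),(0,3)$ give the main term of \eqref{coupling}. All the others have $k+l\ge5$ and are controlled by $\int_{|z|\le r_0}|z|^5|f|\le C\varrho^{13/2}X_i$. This proves the claim.

Summing over $i$, and noting that $F_j=Ds_j(X_{j+1}+F_{j+1})$, we obtain
\begin{gather}
\|v\cdot\nabla\Theta\|_2\le C(F+G),\label{vT}\\
\Big|\int(v\cdot\nabla\Theta)\Phi+\kappa'Ls_jM_{j+1}\Big|\le C\big(\lambda_j^{1/2}s_jX_{j+1}+s_jF_{j+1}+G\big).\label{vT2}
\end{gather}

\emph{Step 2: test functions.} For $\varphi\in V_\ell$, \eqref{Weq} and \eqref{adj} give
\[
\frac d{d\sigma}\int W\varphi=-i\ell\int W\cB\varphi-\int(v\cdot\nabla\Theta)\varphi+\mathcal N(\varphi),
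\]
where
\[
\mathcal N(\varphi)=\int W(U+\cR W+v)\cdot\nabla\varphi+\nu_j\int(W+\Theta)\Delta\varphi .
\]
By \eqref{apriori}, \eqref{Uv}, and $H^3\subset W^{1,\infty}$, we have $|\mathcal N(\varphi)|\le CE\|\varphi\|_{H^3}$. Taking $\varphi=\Phi$ and using \eqref{vT} and \eqref{vT2} gives \eqref{r1} and \eqref{r2}. Testing at time $\sigma'$ against $e^{-i\ell(\sigma-\sigma')\cB}(\varphi-\Pi\varphi)$ and using \eqref{semigroup} gives
\begin{equation}\label{stable}
\Big|\int W(\varphi-\Pi\varphi)\Big|\le C_\varphi I,\qquad\varphi\in V_\ell,\quad\ell\in\{0,3,6,\dots\}.
\end{equation}
Apply this to $\bar y^3$ times a radial cutoff at a large radius $R$. The neglected tail of $M_j$ is at most $CR^{-1/2}X$, so \eqref{r3} follows.

\smallskip
\emph{Step 3: the $L^2$ norm.} Since $\cR$ is skew-adjoint,
\[
\int W\,\cR W\cdot\nabla\Theta=\langle W,\mathcal KW\rangle,\qquad\mathcal K=\frac12\sum_l[\partial_l\Theta,\cR_l].
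\]
The kernel of $\mathcal K$ is $O(\min(|x-y|^{-1},|x-y|^{-2}))$ and vanishes unless $x$ or $y$ lies in $\supp\Theta$. So $\mathcal K$ is compact on $L^2$. The spaces $V_0,V_3,V_6,\dots$ and their conjugates span a dense subspace of the symmetric functions. Hence there are finitely many $\varphi_l$ in these spaces such that
\[
\|\mathcal KW\|_2\le\frac\mu8\|W\|_2+C\sum_l\Big|\int W\varphi_l\Big|
\]
for all real symmetric $W$. The $L^2$ estimate for \eqref{Weq}, together with \eqref{vT} and \eqref{stable}, yields
\begin{equation}\label{L2}
\frac d{d\sigma}\|W\|_2\le\frac\mu8\|W\|_2+C(|a|+I+F+E).
\end{equation}

\emph{Step 4: the weighted norm.} Multiply \eqref{Weq} by $\jp y^9W$ and integrate. The azimuthal fields drop out because the weight is radial. Writing $W_{jj}=W$, we get
\[
X\dot X\le C\sum_i\int\jp y^8|\cR W_{ij}|W^2+CX\big(\|W\|_2+F+E\big).
\]
Take $p=9$ when $i\le j$ and $p=10$ when $i>j$. Then $8p'\le9$. Since $W$ is bounded, the inequalities of H\"older and Young give
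\[
C\int\jp y^8|\cR W_{ij}|W^2\le CX^{2-2/p}\|W_{ij}\|_p\le\frac\mu{32}2^{-|i-j|}X^2+C2^{4|i-j|}X\|W_{ij}\|_p^{p/2}.
\]
By scaling and \eqref{apriori},
\[
\|W_{ij}\|_p^{p/2}\le C2^{5|i-j|}(d_i/d_j)^{p/2+1}\|W_i\|_2 .
\]
The exponents $p/2+1$ are those in the definitions of $F$ and $G$. Therefore
\begin{equation}\label{weighted}
\dot X\le\frac\mu8X+C\big(\|W\|_2+F+E\big).
\end{equation}
For a large constant $C_1$, \eqref{L2} and \eqref{weighted} show that $\tilde X=X+C_1\|W\|_2$ satisfies
\[
\frac{d}{d\sigma}\tilde X\le\frac\mu4\tilde X+C(|a|+I+F+E).
\]
Since $I(\sigma')\le e^{-\mu(\sigma-\sigma')/2}I(\sigma)$ for $\sigma'\le\sigma$, integration gives \eqref{r4}.

Finally, let $g$ be the merged function $\theta_{k+1}$ in the units of ring $k+1$, and let $\hat X=\|\jp y^{9/2}g\|_2$. Then $|\hat X-X_{k+1}|\le C$ and $\|g\|_\infty\le C$. The function $g$ solves the homogeneous equation \eqref{visc}, and the radial part of its velocity comes only from the $w_i$. The computation leading to \eqref{weighted} gives
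\[
\frac d{d\sigma}\hat X\le\Big(\frac\mu8+C\nu_{k+1}\Big)\hat X+C\|W_{k+1}\|_2+CG_{k+1}.
\]
With \eqref{apriori}, this proves \eqref{r5}.
\end{proof}

\subsection{Passing the instability outward}

\begin{proof}[\textbf{Proof of Proposition~\ref{P:cascade}}]
Let $\eta=1-1/L\in(0,\frac12)$. We choose the parameters in the order
\[
C_*,\quad\delta,\quad\eps_0,\quad B,\quad\eta,\quad J,\quad\lambda_*,
\]
each depending on the earlier ones. The numbers $C_*,B,J$ are large, and the others are small. The constants $C$ depend on none of them. We write $o(1)$ for a quantity that tends to $0$ as $\lambda_*\to0$ with the other parameters fixed, uniformly in $n$, $k$, $j$, time, and the sequence $(\lambda_i)$.

The induction hypothesis is that, at time $T_{k+1}$,
\begin{equation}\label{H}
|a_k|\ge Bs_k,\qquad X_j\le J^{k+1-j}\Big(\frac{d_{k+1}}{d_j}\Big)^6\quad(0\le j\le k+1).
\end{equation}
It holds for $k=n$ if $J\ge CB$.

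Assume \eqref{H}. From now on all quantities are functions of $\tau=L^k(t-T_{k+1})$. Let $s=s_k$ and $\mu'=(1-\eta/2)\mu$, so that $\mu'\ge3\mu/4$ and $\mu'-\mu/L=\mu\eta/2$. Define
\[
\cA(\tau)=|a_k(0)|e^{\mu\tau},\qquad\cH(\tau)=\cA(\tau)+Jse^{\mu'\tau},\qquad Z_j=J^{k-j}(d_k/d_j)^6 .
\]
We end the stage at the time $\tau_*$ for which $\cA(\tau_*)=\eps_0$, and set $T_k=T_{k+1}+L^{-k}\tau_*$. Since $Bs\le|a_k(0)|\le CJs$, we have $\tau_*\to\infty$ as $\lambda_*\to0$, and
\begin{equation}\label{tau}
\mu\tau_*\le6\log\frac1{\lambda_k},\qquad Jse^{\mu'\tau_*}\le\frac JB\eps_0e^{-\mu\eta\tau_*/2}=o(1).
\end{equation}
In particular, $\cH\le2\eps_0$ on $[0,\tau_*]$. We will often use that
\[
\int_0^\tau e^{\gamma(\tau-\tau')}\cH(\tau')\,d\tau'\le\frac{\cH(\tau)}{\mu'-\gamma}\qquad(\gamma<\mu').
\]

We claim that on $[0,\tau_*]$,
\begin{equation}\label{boot}
X_j\le C_*Z_j\cH\qquad(0\le j\le k).
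\end{equation}
By \eqref{H}, $X_j(0)\le Z_jJs$, so \eqref{boot} holds strictly at $\tau=0$. In Steps 1--3 we assume \eqref{boot} on an initial subinterval and improve it by a factor of $2$. The claim then follows by continuity.

\smallskip
\emph{Step 1: the forcing terms.} For $i<j\le k$, we have $(d_i/d_j)^{11/2}Z_i=Z_jJ^{j-i}(d_j/d_i)^{1/2}$. Also $Z_j\cH\ge d_{n+1}^6$, so $\nu_j\le\lambda_j^2Z_j\cH$. Summing a geometric series gives, for small $\lambda_*$,
\begin{equation}\label{Gj}
G_j+\bar\lambda_jX_j\le\bar\lambda_j^{1/4}Z_j\cH\qquad(j\le k).
\end{equation}
In the same way, $G_{k+1}\le1+2DC_*\lambda_k^{-11/2}\cH$. Now apply \eqref{r5}, with $\sigma=L\tau\le2\tau$ and $X_{k+1}(0)\le1$. This gives
\begin{equation}\label{Fk}
F_k=DsX_{k+1}\le Cse^{\mu\tau/2}+\lambda_k^{1/4}\cH\le C\cH .
\end{equation}
By \eqref{lambda}, $\bar\lambda_k\le\lambda_k^{1/2}$. Hence
\begin{equation}\label{FEk}
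F_k+E_k\le Cse^{\mu\tau/2}+C_*^2\cH^2+2\lambda_k^{1/8}\cH .
\end{equation}
For $j<k$, we have $Z_j=o(1)$, and $(d_i/d_j)^6Z_i=J^{j-i}Z_j$ for $j<i\le k$. So for $J\ge2D$, \eqref{boot}, \eqref{Gj}, and \eqref{Fk} give
\begin{equation}\label{FEj}
F_j\le CC_*J^{-1}Z_j\cH,\qquad E_j=o(1)Z_j\cH\qquad(j<k).
\end{equation}

\emph{Step 2: ring $k$.} By \eqref{tau} and $s\le|a_k(0)|/B$,
\begin{gather*}
\int_0^{\tau_*}e^{-\mu\tau}\cH^2\,d\tau\le C\eps_0|a_k(0)|+CJ^2s^2e^{\mu'\tau_*}\le(C\eps_0+o(1))|a_k(0)|,\\
\lambda_k^{1/8}\int_0^{\tau_*}e^{-\mu\tau}\cH\,d\tau\le\lambda_k^{1/8}\tau_*\big(|a_k(0)|+Js\big)=o(1)|a_k(0)| .
\end{gather*}
Integrating \eqref{r1} and using \eqref{FEk}, we find that
\begin{equation}\label{ak}
|a_k(\tau)-a_k(0)e^{\zeta\tau}|\le\Big(\frac CB+CC_*^2\eps_0+o(1)\Big)\cA\le\delta\cA,
\end{equation}
by the choice of $\eps_0$, $B$, and $\lambda_*$. The bound \eqref{FEk} also gives
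\begin{equation}\label{Ik}
I_k\le CJse^{\mu'\tau}+\big(CC_*^2\eps_0+o(1)\big)\cH .
\end{equation}
As $C_*^2\eps_0\le1$ and $\delta\le1/4$, \eqref{r4} yields $X_k\le C\cH$. This is at most $\frac12C_*\cH$ for large $C_*$.

\smallskip
\emph{Step 3: the outer rings.} Let $j<k$. The time of ring $j$ is $L^{j-k}\tau\le\tau/L$. Combining \eqref{r1}, \eqref{r4}, and \eqref{FEj},
\begin{align*}
X_j(\tau)&\le Ce^{\mu\tau/L}X_j(0)+C\int_0^\tau e^{\mu(\tau-\tau')/L}(F_j+E_j)\,d\tau'\\
&\le\Big(C+\frac{CC_*}{J\eta}+o(1)\Big)Z_j\cH .
\end{align*}
If $J\ge C_*/\eta$ and $C_*$ is large, this is at most $\frac12C_*Z_j\cH$. This proves \eqref{boot}.

\smallskip
\emph{Step 4: the seed on ring $k-1$.} Suppose that $k\ge1$. Choose $\eps_0$ so that $C_\delta C_*^2\eps_0\le\delta$. By \eqref{r3}, \eqref{boot}, \eqref{ak}, and \eqref{Ik},
\[
|M_k-\kappa a_k(0)e^{\zeta\tau}|\le CC_*\delta\cA+C_\delta'Jse^{\mu'\tau}.
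\]
Insert this into \eqref{r2} with $j=k-1$, and use \eqref{Fk}, \eqref{FEj}, and $Z_{k-1}=Js_{k-1}$. In the time $\tau$, the result is
\begin{gather*}
\frac{da_{k-1}}{d\tau}-\frac\zeta La_{k-1}=s_{k-1}\big(\kappa\kappa'a_k(0)e^{\zeta\tau}+\mathcal E\big),\\
|\mathcal E|\le CC_*\delta\cA+C_\delta''Jse^{\mu'\tau}.
\end{gather*}
The forcing is nearly resonant. Its main term contributes to $a_{k-1}(\tau_*)/s_{k-1}$ the amount
\[
\kappa\kappa'a_k(0)\,\frac{e^{\zeta\tau_*}-e^{\zeta\tau_*/L}}{\eta\zeta},\qquad\text{of modulus}\quad\frac{|\kappa\kappa'|\,\eps_0}{|\zeta|\,\eta}\,(1+o(1)).
\]
By \eqref{tau}, $\mathcal E$ contributes at most $CC_*\delta\eps_0/\eta+o(1)$, and the initial value contributes at most $CJ^2se^{\mu\tau_*/L}=o(1)$. Choose $\delta$ so that $CC_*\delta\le|\kappa\kappa'|/(4|\zeta|)$. Then
\[
|a_{k-1}(\tau_*)|\ge\frac{|\kappa\kappa'|\,\eps_0}{2|\zeta|\,\eta}\,s_{k-1}\ge Bs_{k-1}
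\]
for small $\eta$. This last choice is possible because $\eps_0$ and $B$ do not depend on $\eta$.

\smallskip
\emph{Step 5: the end of the stage.} Since $4C_*\eps_0\le1$, \eqref{boot} gives $X_j(\tau_*)\le Z_j/2$ for $j\le k$. Merging $w_{k+1}$ into $w_k$ adds to $X_k$ at most
\[
C\lambda_k^2\|W_{k+1}\|_2+C\lambda_k^{13/2}X_{k+1},
\]
which is $o(1)$ by \eqref{Fk}. Together with Step 4, this proves \eqref{H} with $k-1$ in place of $k$.

At time $T_k$, \eqref{ak} gives $|a_k|\ge3\eps_0/4$. The radial functions $\bar\theta_i$ are orthogonal to $\Phi$, and $\sum_{i\ne k}\|W_{ik}\|_2\le C\lambda_k^2+G_k=o(1)$. This proves the lower bound in the proposition. The bound on $T_k$ follows from \eqref{tau}.
\end{proof}

\subsection{The Osgood threshold}
We first check that admissible solutions satisfy \eqref{Serfati}. For such solutions $\theta u\in L^\infty_tL^2$, so the components of $S_NK(x-\cdot)\in H^1$ may be used as test functions. This gives
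\begin{equation}\label{lowSerfati}
S_N(u(t)-u_0)=-\int_0^t(S_N\nabla K)\stardot(\theta u)\,ds .
\end{equation}
The constitutive law gives $H_Nu=(H_NK)*\theta$, so \eqref{lowSerfati} is equivalent to \eqref{Serfati}.

\begin{proof}[\textbf{Proof of Theorem~\ref{T:nonunique}}]
(i) Take $L$ and $\lambda_*$ from Proposition~\ref{P:cascade}, and let $p_k=\inf\{p\ge2:\Gamma(p)\ge L^k\}$. On $(p_k,p_{k+1})$ we have $\Gamma<L^{k+1}$. So $\sum(p_{k+1}-p_k)L^{-k}<\infty$, and summation by parts gives $\sum p_kL^{-k}<\infty$. Define
\[
\log\frac1{\lambda_k}=\log\frac1{\lambda_*}+\sum_{i\ge0}2^{-i}p_{k+1+i}.
\]
Because $L<2$, the series converges and
\begin{equation}\label{sum}
\sum_kL^{-k}\log\frac1{\lambda_k}<\infty .
\end{equation}
Also $\log(1/\lambda_{k+1})\le2\log(1/\lambda_k)$, so \eqref{lambda} holds.

Let $\theta_0=\sum_{k\ge0}\bar\theta_k$. This function is radial, compactly supported, and smooth away from $0$. Given $p\ge2$, let $k_0$ be the largest index with $p_{k_0}<p$, or $0$ if there is none. Then $L^{k_0}\le\Gamma(p)$. For $k>k_0$, we have $\lambda_{k-1}^{2/p}\le e^{-2p_k/p}\le e^{-2}$. Hence
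\[
\|\nabla\theta_0\|_p\le C\sum_kL^kd_k^{2/p}\le C_LL^{k_0}\le C_L\Gamma(p).
\]
The convergence of this series also shows that $\theta^n(0)\to\theta_0$ in $W^{1,p}$. The constant $C_L$ is removed at the end by the symmetry $\theta\mapsto c\,\theta(ct,x)$.

The $\theta^n$ are bounded in $L^\infty_t(L^2\cap L^\infty)$. Testing \eqref{visc} against $S_0K(-\cdot)$ shows that the functions $m_n=S_0\cR\theta^n(\cdot,0)$ are bounded and equi-Lipschitz. So Lemma~\ref{L:compact} applies with $\omega=1$ and $P_n=0$. Along a subsequence, $\theta^n(t)\rightharpoonup\theta(t)$ in $L^2$, locally uniformly in $t$. The limit has $u=\cR\theta$ and is an admissible solution with datum $\theta_0$.

Pass to a further subsequence along which, for every $k$, the times $T_k$ of Proposition~\ref{P:cascade} converge to some $t_k$. By \eqref{sum}, $t_k\to0$. In the limit,
\begin{equation}\label{nonradial}
\int\theta(t_k,d_ky)\Phi(y)\,dy\ne0\qquad\text{for every }k .
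\end{equation}
This integral vanishes for the radial function $\theta_0$, so $t_k>0$ and $\theta$ is not stationary. Each rotation $\theta(t,e^{i\vartheta_0}x)$ is again an admissible solution with datum $\theta_0$, and is the limit of the rotated viscous solutions. The rotation multiplies the integral in \eqref{nonradial} by $e^{3i\vartheta_0}$. So the solutions with $0\le\vartheta_0<2\pi/3$ differ from one another at every $t_k$.

\smallskip
(ii) Let $\theta$ be the given solution, let $\tilde\theta$ be another admissible solution with the same datum, and put $w=\tilde\theta-\theta$. On $[0,T]$ we have $\theta\in L^\infty_tH^1$ and $\partial_t\theta\in L^\infty_tL^2$. Thus $\|\theta(t)\|_2$ is constant, and $\theta$ is a valid test function for $\tilde\theta$. Using $\|\tilde\theta(t)\|_2\le\|\theta_0\|_2$, we obtain
\[
\|w(t)\|_2^2\le z(t):=\delta+2\int_0^t\Big|\int w\,\cR w\cdot\nabla\theta\,dx\Big|\,ds
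\]
for every $\delta>0$. For $p\ge2$ we have $2p'\in(2,4]$. Since $w$ is bounded,
\[
z'\le C\Gamma(p)\|w\|_{2p'}^2\le C\Gamma(p)z^{1-1/p},
\]
with $C$ independent of $p$. As long as $z<e^{-2}$, take $p=\log(1/z)$. This gives
\[
\int_{\log(1/z(t))}^{\log(1/\delta)}\frac{dp}{\Gamma(p)}\le Ct .
\]
Since the integral diverges at infinity, $z(T)\to0$ as $\delta\to0$. Hence $w=0$ on $[0,T]$.
\end{proof}

\section{A priori estimates and the Serfati identity}\label{S:apriori}

\noindent We will use viscous solutions in moving frames. If $\tilde\theta$ solves \eqref{visc} with velocity $\cR\tilde\theta$, then $\theta(t,x)=\tilde\theta(t,x+z(t))$ solves it with velocity $u=\cR\theta-z'(t)$, where $z(0)=0$. Given $m_0\in\R^2$, two choices of $z$ will be useful.
\begin{enumerate}
\item[(A)] Take $z'$ constant, with $S_0u(0,0)=m_0$.
\item[(B)] Solve $z'=S_0\cR\tilde\theta(t,z)-m_0$. Then $u=\cR_0\theta+m_0$ at all times.
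\end{enumerate}

The first frame is used for bounded data.

\begin{lemma}\label{L:bounded}
If $\theta\in L^\infty$ and $(\theta,u)$ satisfies the constitutive law, then
\begin{equation}\label{flux}
\big|(S_N\nabla K)\stardot(\theta u)(x)\big|\le C2^N\|\theta\|_\infty\big(|S_Nu(x)|+\|\theta\|_\infty\big).
\end{equation}
A viscous solution in frame \textup{(A)} satisfies
\begin{equation}\label{viscSerfati}
\partial_tS_Nu=-(S_N\nabla K)\stardot(\theta u)+\nu(S_N\Delta K)*\theta .
\end{equation}
For $\nu\le1$, the function $S_0u(\cdot,0)$ is bounded and Lipschitz on $[0,T]$, with bounds depending only on $T$, $m_0$, and $\|\theta(0)\|_\infty$.
\end{lemma}

\begin{proof}
We have $|S_N\nabla K(y)|\le C2^{3N}\jp{2^Ny}^{-3}$, so \eqref{flux} follows from \eqref{BMO1}. Convolving \eqref{visc} with $S_NK$ gives \eqref{viscSerfati}. The last statement follows from the case $N=0$, the maximum principle, and Gr\"onwall's inequality.
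\end{proof}

The second frame is used for unbounded data. Averaging $\omega(rs)$ against a smooth probability density in $s\in[1,2]$ produces a comparable growth bound. So we may assume that $\omega$ is smooth, with $0\le r\omega'\le\omega$ and $r^2|\omega''|\le C\omega$. Since $\omega(r)/r$ is nonincreasing,
\[
\frac{\omega(\rho)\log\rho}{2\rho}\le\int_{\sqrt\rho}^\rho\frac{\omega(r)}{r^2}\,dr .
\]
Therefore
\begin{equation}\label{eps}
\eps(\rho):=\frac{\omega(\rho)\log\rho}\rho+\int_\rho^\infty\frac{\omega(r)}{r^2}\,dr\longrightarrow0\quad\text{as }\rho\to\infty .
\end{equation}

\begin{prop}\label{P:barrier}
Let $(\theta,u)$ be a viscous solution in frame \textup{(B)}, with $\nu\le1$. Suppose that $|\theta(0)|\le\omega(\jp x)+f$, where $0\le f\in C_c^\infty$ and $\|f\|_Y\le N_0$. Then for each $T>0$ there is a constant $C_T$, depending only on $T,\omega,m_0,N_0$, such that on $[0,T]$,
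\[
|\theta|\le C_T\,\omega(\jp x)+P,\qquad\|P(t)\|_Y\le C_T,\qquad\|P(t)\|_{Y_M}\le C_T\big(\|f\|_{Y_M}+M^{-1}\big).
\]
\end{prop}

\begin{proof}
Let $R$ be large, depending only on $T,\omega,m_0,N_0$. Put $\rho_R=(R^2+|x|^2)^{1/2}$, and define the barrier $b=e^{t/T}\omega(\rho_R)$. Then $|\nabla b|\le b/\rho_R$ and $|\Delta b|\le Cb/R^2$. For large $R$ we have $b\le\rho_R$ on $[0,T]$, and
\[
(\partial_t+u\cdot\nabla-\nu\Delta)b\ge\frac b{\rho_R}\Big(\frac{\rho_R}{2T}-|u|\Big)\ge-\Sigma,\qquad\Sigma:=\Big(|u|-\frac{\rho_R}{2T}\Big)_+ .
\]
Since $u$ is bounded, $\Sigma$ is bounded and compactly supported. Let $P\ge0$ solve
\[
(\partial_t+u\cdot\nabla-\nu\Delta)P=\Sigma,\qquad P(0)=f .
\]
By the comparison principle, $|\theta|\le b+P$. Write $\theta=g+e$, where $g$ is the truncation of $\theta$ at the levels $\pm b$. Then $|g|\le b$, $|e|\le P$, and
\[
u=\cR_0g+\cR e+m_0-S_0\cR e(0),\qquad|S_0\cR e(0)|\le C\|P\|_Y .
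\]

Assume for the moment that $\|P\|_Y\le N_1$, where $N_1$ will be chosen independently of $R$. Consider a shell $\{\rho\le\rho_R<2\rho\}$, where $\rho=2^iR$ and $i\ge0$, and let $g_\rho=1_{B_{4\rho}}g$. Then $|g_\rho|\le C\omega(\rho)$. On the shell, the kernel bounds give
\[
|\cR_0g-\cR g_\rho|\le\int_{B_{4\rho}}|S_0K(-y)||g|\,dy+C\rho\int_{B_{4\rho}^c}\frac{|g|}{|y|^3}\,dy\le C\rho\,\eps(\rho).
\]
By \eqref{eps}, we can take $R$ so large that $C\rho\,\eps(\rho)+|m_0|+CN_1\le\rho/(4T)$ for all $\rho\ge R$. Then $\Sigma\le|\cR e|+\Sigma_0$, where on each shell
\[
\Sigma_0=\Big(|\cR g_\rho|-\frac\rho{4T}\Big)_+ .
\]
For $q\ge2$ and $s,\lambda>0$, we have $(s-\lambda)_+^2\le\lambda^{2-q}s^q$. Since $\|\cR g_\rho\|_q\le Cq\,\omega(\rho)\rho^{2/q}$, it follows that
\[
\int_{\text{shell}}\Sigma_0^2\le T^{-2}\rho^4\Big(\frac{CqT\omega(\rho)}\rho\Big)^q .
\]
Take $q=10\log\rho$. By \eqref{eps}, the expression in parentheses is at most $\exp(-1)$ when $R$ is large. So on the shell, $\Sigma_0$ has $L^2$ norm at most $T^{-1}\rho^{-3}$ and $L^1$ norm at most $CT^{-1}\rho^{-2}$. Summing over the shells gives $\|\Sigma_0\|_Y+\|\Sigma_0\|_2\le1/T$ for large $R$.

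The linear evolution contracts $Y$ and $Y_M$, and $\cR$ is bounded on both. Duhamel's formula therefore gives
\begin{align*}
\|P(t)\|_Y&\le N_0+1+C\int_0^t\|P\|_Y\,ds,\\
\|P(t)\|_{Y_M}&\le\|f\|_{Y_M}+M^{-1}+C\int_0^t\|P\|_{Y_M}\,ds .
\end{align*}
Take $N_1=2(N_0+1)\exp(CT)$. The first inequality improves the assumption to $\|P\|_Y\le N_1/2$, so by continuity it holds on all of $[0,T]$. The second gives the bound in $Y_M$. Finally, $b\le3R\,\omega(\jp x)$.
\end{proof}

\section{Existence of a global weak solution}\label{S:exist}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:exist}}]
Write $u_0=\cR_0\theta_0+m_0$. Let $\psi_n\ge0$ be a standard mollifier supported in $B_{1/n}$. We take $\nu_n=1/n$ and the data $\theta_n(0)=\psi_n*(1_{B_n}\theta_0)$.

\smallskip\noindent\emph{General data.} Write $\theta_0=f+g$ with $f\in Y$ and $g\in L^\infty_\omega$. After multiplying $\omega$ by a constant,
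\[
|\theta_n(0)|\le\omega(\jp x)+f_n,\qquad f_n=\psi_n*(1_{B_n}|f|).
\]
The norms of $f_n$ in $Y$ and $Y_M$ are at most those of $f$. In frame (B) we have $m_n\equiv m_0$, and Proposition~\ref{P:barrier} supplies the remaining hypotheses of Lemma~\ref{L:compact}. The limit is a global weak solution.

\smallskip\noindent\emph{Bounded data.} Let $A=\|\theta_0\|_\infty$, and use frame (A) instead. Then $|\theta_n|\le A$. By Lemma~\ref{L:bounded}, Lemma~\ref{L:compact} applies with $\omega=1$ and $P_n=0$. The limit is a global weak solution with $|\theta|\le A$.

We now pass to the limit in the time integral of \eqref{viscSerfati}. The viscous term is $O(\nu_n)$. We have
\[
S_Nu_n(t,x)=m_n(t)+\int\big(S_NK(x-y)-S_0K(-y)\big)\theta_n(t,y)\,dy,
\]
and this kernel is integrable, so $S_Nu_n\to S_Nu$ pointwise. The components of the nonlinear term are $\int\theta_nu_n\cdot\nabla\phi$, where $\phi$ is a component of $S_NK(x-\cdot)$. Split $\phi$ with a smooth cutoff at radius $\rho$. The compactly supported part converges by Lemma~\ref{L:compact}. The rest is bounded by
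\[
CA\int_{|y|>\rho}|y|^{-3}|u_n|\,dy\le C\,\frac{\log\rho}\rho,
\]
uniformly in $n$ and $t\in[0,T]$, because $u_n$ is bounded in $BMO$ and $m_n$ is bounded. This proves \eqref{lowSerfati}, and hence \eqref{Serfati}.

Finally, suppose that $u_0\in L^2_{ul}$. Given $t$, choose $N\le0$ with $1+tA\le2^{-N}<2(1+tA)$. Since $2^NtA\le1$, \eqref{lowSerfati}, \eqref{flux}, and Gr\"onwall's inequality give
\[
|S_Nu(t,x)|\le C\big(|S_Nu_0(x)|+A\big)\le C\big(\|u_0\|_{L^2_{ul}}+A\big)
\]
for every $x$. Combining this with \eqref{BMO2} and $1+|N|\le C\log(2+tA)$ proves \eqref{log}.
\end{proof}

\end{document}
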